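\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\CP{\mathbb{CP}}
\def\d{{\rm d}}
\def\w{\wedge}
\def\ddb{i\partial\bar\partial}
\def\nm#1{\Vert #1\Vert}
\def\an#1{\langle#1\rangle}
\begin{document}
\title{A construction of ALE 8-manifolds with holonomy Spin(7)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{s1}

The group $\Spin(7)$ is one of the two exceptional entries in Berger's
list \cite{Ber} of Riemannian holonomy groups. Metrics with this holonomy
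were found locally by Bryant \cite{Bry}, and on a complete manifold by
Bryant and Salamon \cite{BrSa}. The first compact examples are due to Joyce,
who gave two constructions \cite{Joy1,Joy2}. The second runs as follows.
\begin{itemize}
\item[(a)] Take a compact Calabi--Yau 4-orbifold $Y$ with singular points
of type $\frac14(1,1,1,1)$ and simply-connected nonsingular set, and an
antiholomorphic involution $\sigma$ fixing just the singular points.
\item[(b)] Resolve the singular points of the $\Spin(7)$-orbifold
$Z=Y/\an\sigma$ using {\it Asymptotically Locally Euclidean} (ALE)
manifolds with holonomy $\Z_2\ltimes\SU(4)$, to get a compact 8-manifold $M$.
\item[(c)] Deform the glued $\Spin(7)$-structure on $M$ to a torsion-free
one. For suitable choices in (b) it has holonomy $\Spin(7)$. This is the
main theorem \cite[Th.~5.14]{Joy2}.
\end{itemize}

Clancy \cite{Cla} and Lee \cite{Lee} found further orbifolds to which this
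applies. Kovalev \cite{Kov} proved a version for asymptotically cylindrical
orbifolds with the same singularities, and Doi and Yotsutani \cite{DoYo}
made compact examples by gluing such pieces. Majewski \cite{Maj} resolves
compact $\Spin(7)$-orbifolds with singular strata of positive dimension.
Other complete noncompact examples have been given by Foscolo \cite{Fos}
and Lehmann \cite{Leh}, among others.

None of these manifolds is ALE. Joyce observed in \cite[\S4]{Joy2} that no
ALE manifold with holonomy equal to $\Spin(7)$ was known, and as far as we
are aware this has remained so. (The group $\Spin(7)$ is listed in
\cite[Rem.~1.4]{KrPe} as occurring for ALE manifolds, with a reference to
Joyce's work. But the ALE $\Spin(7)$-manifolds constructed in \cite{Joy2}
have holonomy $\Z_2\ltimes\SU(4)$.)

In this paper we extend Joyce's theorem in two directions. Firstly, $Y$
need not be compact. It may be any complete orbifold of bounded geometry,
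and if $Z$ is asymptotically conical or ALE then so is $M$. Secondly, the
singular points of $Y$ may be of any of the types
\[
\tfrac1m(1,k,k^2,k^3),\qquad m=1+k+k^2+k^3,\qquad k=1,3,5,\dots,
\]
Joyce's case being $k=1$. If a point with $k>1$ occurs, then $M$ has
holonomy $\Spin(7)$ with no assumption on the fundamental group, and even
if $Y$ is flat. This is our main result, Theorem \ref{main}.

The basic new case is $Y=\C^4/\Z_m$. It shows that {\it there are
infinitely many topologically distinct ALE manifolds with holonomy
exactly} $\Spin(7)$. For each odd $k\ge3$ we get a simply-connected one
$X^k$, asymptotic to $\R^8/G_k$ for a group $G_k$ of order $2m$, with
\[
b^2(X^k)=\tfrac1{12}(k^2-1)(k+3)\quad\text{and}\quad
b^4(X^k)=\tfrac13k(k^2+2).
\]
To our knowledge these are the first Ricci-flat ALE manifolds, in any
dimension, which are not covered by K\"ahler manifolds.

The key point is that $\C^4/\Z_m$ has a $\sigma$-invariant partial crepant
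resolution whose only singularity is one point of type $\frac14(1,1,1,1)$.
We resolve that point as in (b), in a way incompatible with the complex
structure.

Section \ref{s2} gives background material, and \S\ref{s3} proves a gluing
theorem for complete $\Spin(7)$-orbifolds. The partial resolutions are
constructed in \S\ref{s4}, and \S\ref{s5} proves the main results. In
\S\ref{s6} we use a triangulation from \S\ref{s4} to make a compact
manifold with holonomy $\Spin(7)$ and $b^2=208$; the examples of
\cite{Joy2} have $b^2\le4$. We end with some remarks in \S\ref{s7}.

\section{Background on $\Spin(7)$ and ALE manifolds}\label{s2}

The following facts are in \cite[Ch.~10]{Joy3}. Let $\omega_0$ be the
standard K\"ahler form on $\C^4=\R^8$ and $\theta_0=\d z_1\w\cdots\w\d z_4$.
Then $\Spin(7)$ is the stabilizer of
$\Omega_0=\frac12\omega_0\w\omega_0+\mathop{\rm Re}\theta_0$. A
$\Spin(7)$-{\it structure} is a 4-form $\Omega$ which is pointwise
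equivalent to $\Omega_0$. It determines a metric $g$ and an orientation. It
is {\it torsion-free} if $\d\Omega=0$, and then $\nabla\Omega=0$, so that
$\Hol(g)\subseteq\Spin(7)$ and $g$ is Ricci-flat. A manifold or orbifold with a
torsion-free $\Spin(7)$-structure is a $\Spin(7)$-{\it manifold} or
{\it orbifold}. All our manifolds and orbifolds are connected.

There is a smooth $\GL(8,\R)$-equivariant retraction $\Theta$ of a
neighbourhood of the orbit of $\Omega_0$ onto the orbit, and anti-self-dual
4-forms are tangent to the orbit. So if $\Omega$ is a $\Spin(7)$-structure
and $\eta$ a small anti-self-dual 4-form, we get a $\Spin(7)$-structure
\begin{equation}\label{Feq}
\Theta(\Omega+\eta)=\Omega+\eta-F(\eta).
\end{equation}
In any frame identifying $\Omega$ with $\Omega_0$, the map $F$ is one fixed
smooth function, with $F(0)=0$ and $F'(0)=0$.

We recognize full holonomy by a criterion of Bryant \cite[pp.~565--566]{Bry}.

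\begin{thm}\label{bryant}
A simply-connected $\Spin(7)$-manifold has holonomy $\Spin(7)$ if and only
if it has no nonzero parallel $1$-forms or $2$-forms.
\end{thm}

On a Riemannian cone with radius function $r$, we write
$T=O_\infty(r^\nu)$ if $|\nabla^lT|=O(r^{\nu-l})$ as $r\to\infty$ for all
$l\ge0$.

\begin{dfn}
A complete Riemannian orbifold with finitely many singular points has
{\it bounded geometry} if the curvature and each of its derivatives is
bounded, and the injectivity radius has a positive lower bound outside a
compact set. A complete $\Spin(7)$-orbifold is {\it asymptotically conical
with rate} $\nu<0$ if the complement of a compact set is identified with
the end of a cone over a compact manifold, with conical $\Spin(7)$-form
$\Omega_C$, so that $\Omega-\Omega_C=O_\infty(r^\nu)$. It is {\it ALE} if
$\nu=-8$ and the cone is $(\R^8/G,\Omega_0)$, for a finite group
$G\subset\Spin(7)$ acting freely on $\R^8\setminus\{0\}$.
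\end{dfn}

This is the decay required in \cite[Def.~4.2]{Joy2}. Compact and
asymptotically conical orbifolds with isolated singularities have bounded
geometry.

Next we state a case of the ALE Calabi conjecture. It was proved for
manifolds by Joyce \cite{Joy4}, and for orbifolds by Faulk
\cite[Th.~1.1(ii)]{Fau}.

\begin{thm}\label{calabi}
Let $(Y,\omega)$ be a complete K\"ahler $4$-orbifold which outside a compact
set is isomorphic to the end of $(\C^4/H,\omega_0)$, where $H\subset\SU(4)$
is finite and acts freely on $\C^4\setminus\{0\}$. For each smooth,
compactly-supported function $f$ on $Y$ there is a unique smooth
$u=O_\infty(r^{-5})$ such that $\omega+\ddb u$ is positive and
$(\omega+\ddb u)^4=e^f\omega^4$.
\end{thm}

We shall use the following lemma twice to sharpen a rate of decay.

\begin{lem}\label{newton}
Let $f$ be smooth and integrable on $\R^8$, with $f=O_\infty(r^{-8})$. Then
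its Newtonian potential $u$, which solves $\Delta u=f$, is $O_\infty(r^{-6})$.
\end{lem}

\begin{proof}
Given $x$ with $|x|$ large, use a cut-off function to write $f=f_1+f_2$,
with $f_1$ supported in $B_{|x|/2}(x)$ and $f_2=0$ on $B_{|x|/4}(x)$. The
kernel is a multiple of $|x-y|^{-6}$. Putting the derivatives on $f_1$, we
see that $f_1$ contributes $O(|x|^2|x|^{-8-l})$ to $\nabla^lu(x)$. Putting
them on the kernel, we see that $f_2$ contributes $O(|x|^{-6-l}\nm f_{L^1})$.
\end{proof}

\section{Resolving complete $\Spin(7)$-orbifolds}\label{s3}

The gluing below, and the equation we solve, are those of Joyce
\cite{Joy1,Joy2}. We must show that compactness can be dispensed with, and
control the solution at infinity. Throughout we use the norm
\[
\nm\psi=\nm\psi_{L^2}+\nm\psi_{C^{2,1/2}}.
\]

\subsection{Deforming to a torsion-free $\Spin(7)$-structure}

\begin{prop}\label{perturb}
Given positive constants $\mu,\nu_0,\nu_1,\dots$ there exist $\kappa,K>0$
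with the following property. Let $(\Omega,g)$ be a complete
$\Spin(7)$-structure on a manifold $M$, with injectivity radius at least
$\mu$ and $|\nabla^lR(g)|+|\nabla^l\Omega|\le\nu_l$ for all $l$. Let $\phi$
be a smooth, compactly-supported $4$-form with $\d\Omega+\d\phi=0$ and
$\nm\phi\le\kappa$. Then there is a smooth anti-self-dual $4$-form $\eta$
with $\nm\eta\le K\nm\phi$ such that $\Theta(\Omega+\eta)$ is torsion-free.
\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projection from $L^2(\Lambda^4)$ onto the
closure of $\d^*C_c^\infty(\Lambda^5)$, and set $L\psi=\Pi\psi-*\Pi\psi$.
Then $L\psi$ is anti-self-dual, and $\nm{L\psi}_{L^2}\le2\nm\psi_{L^2}$.
The form $\psi-\Pi\psi$ is weakly closed by definition of $\Pi$. So is
$*\Pi\psi$, being a limit of exact forms. As $\d^*=-{*\d*}$, this gives
\[
\d L\psi=\d\psi\quad\text{and}\quad\d^*L\psi=*\d\psi
\]
in the weak sense. Apply elliptic regularity and the interior Schauder
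estimate for $\d+\d^*$ on balls of a fixed radius. We get
$\nm{L\psi}\le C_1\nm\psi$, where $C_1$ depends only on $\mu$ and the $\nu_l$.

Since $F$ vanishes to second order and the derivatives of $\Omega$ are
bounded, there is a similar constant $C_2$ such that
\[
\nm{F(\eta)-F(\eta')}\le C_2\bigl(\nm\eta+\nm{\eta'}\bigr)\nm{\eta-\eta'}
\]
when $\nm\eta$ and $\nm{\eta'}$ are small. Hence for small $\kappa$ the map
$\eta\mapsto L(\phi+F(\eta))$ is a contraction of the closed ball of radius
$2C_1\nm\phi$ in the Banach space of anti-self-dual forms of finite norm.
Its fixed point satisfies $\d\eta=\d\phi+\d F(\eta)$, so
$\Theta(\Omega+\eta)$ is closed by \eqref{Feq}.

On anti-self-dual forms we have $\Delta=(1-*)\d^*\d$. Therefore
\begin{equation}\label{elleq}
\Delta\eta=(1-*)\d^*\d\bigl(\phi+F(\eta)\bigr).
\end{equation}
As $F'(\eta)$ is small, this is a quasilinear elliptic system for $\eta$,
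and its $C^{2,1/2}$ solutions are smooth.
\end{proof}

\subsection{The gluing construction}

Let $(Z,\Omega_Z)$ be a $\Spin(7)$-orbifold of bounded geometry with
singular points $p_1,\dots,p_s$. Identify $(T_{p_j}Z,\Omega_Z)$ with
$(\R^8/\Gamma_j,\Omega_0)$, and suppose that $(W_j,\Omega_j)$ is an ALE
$\Spin(7)$-manifold asymptotic to $\R^8/\Gamma_j$. Let $M$ be the manifold
made by replacing a small ball about each $p_j$ by a large compact piece
of~$W_j$.

\begin{thm}\label{glue}
For small $t>0$ there are complete torsion-free $\Spin(7)$-structures
$(\tilde\Omega^t,\tilde g^t)$ on $M$ such that
\begin{itemize}
\item[\rm(i)] if $Z$ is asymptotically conical with rate $\nu$ then so is
$M$, with the same cone and rate $\max(\nu,-4)$;
\item[\rm(ii)] if $Z$ is ALE then so is $M$; and
\item[\rm(iii)] if for some $j$ the map $\pi_1(W_j)\to\pi_1(M)$ is trivial
and $W_j$ has no nonzero parallel $1$-forms or $2$-forms, then
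$\Hol(\tilde g^t)=\Spin(7)$.
\end{itemize}
\end{thm}

\begin{proof}
In normal coordinates at $p_j$ we have $\Omega_Z-\Omega_0=O(r^2)$, since
$\Omega_Z$ is parallel. Dilate $Z$ by $t^{-1}$. Integrating along rays from
$0$ in the dilated coordinates, we find that on a ball $r\le\epsilon/t$
\[
t^{-4}\Omega_Z=\Omega_0+\d\rho_j^t,\quad\text{where}\quad
|\nabla^l\rho_j^t|\le C_lt^2r^{3-l}.
\]
Here $\epsilon$ and the $C_l$ are independent of $t$. Integrating along rays
from infinity gives $\Omega_j=\Omega_0+\d\tau_j$ on the end of $W_j$, with
$\tau_j=O_\infty(r^{-7})$.

Put $R=t^{-1/5}$, and form $M$ by joining $W_j$ to the dilated $Z$ along the
annulus $R\le r\le2R$. Fix a smooth function $\lambda$ with $\lambda(x)=0$
for $x\le1$ and $\lambda(x)=1$ for $x\ge2$. Let $\xi^t$ be the closed 4-form
on $M$ which equals $\Omega_j$ inside the annuli, $t^{-4}\Omega_Z$ outside
them, and
\[
\Omega_0+\d\bigl(\lambda(r/R)\rho_j^t+(1-\lambda(r/R))\tau_j\bigr)
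\]
on them. As $t^2R^2=R^{-8}$, we have
$|\nabla^l(\xi^t-\Omega_0)|=O(R^{-8-l})$ on the annuli.

Set $\Omega^t=\Theta(\xi^t)$ and $\phi^t=\xi^t-\Omega^t$. Then $\phi^t$ is
supported in the annuli, which have volume $O(R^8)$, and so
$\nm{\phi^t}=O(R^{-4})$. The $\Omega^t$ satisfy the hypotheses of Proposition
\ref{perturb} with $\mu,\nu_l$ independent of $t$, because the $W_j$ are
fixed, $Z$ has been enlarged, and the annuli are nearly flat. So for small
$t$ we obtain a torsion-free $\tilde\Omega^t=\Theta(\Omega^t+\eta)$ with
$\nm\eta=O(R^{-4})$. Its metric is uniformly equivalent to that of
$\Omega^t$, and hence complete. Also $\tilde\Omega^t\to\Omega_j$ in $C^2$ on
compact subsets of $W_j$ as $t\to0$.

(i) Fix $t$, and dilate the coordinates at infinity so that $\Omega^t$ is
asymptotic to $\Omega_C$. On the end $\phi^t=0$ and $\Omega^t$ is parallel,
so $\d F(\eta)$ is linear in $\nabla\eta$, with coefficients given by
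$F'(\eta)$. We may thus regard \eqref{elleq} as a homogeneous linear system
in divergence form, whose coefficients differ from those of $\Delta$ by
$O(|\eta|)$. Now $\eta\to0$ at infinity, as it is Lipschitz and in $L^2$.

For small fixed $\delta>0$ and $x$ far out on the end, rescale the ball of
radius $\delta r(x)$ about $x$ to a unit ball $B_1$, scaling $\eta$ and
$\Omega^t$ by the same factor. These balls have uniformly bounded geometry,
$|\eta|$ is unchanged, and $\nm\eta_{L^2(B_1)}=O(r(x)^{-4})$. The interior
$L^p$ estimate for divergence form systems persists under perturbations of the
coefficients which are small in $C^0$. It gives
$\nm\eta_{W^{1,10}(B_{1/2})}=O(r(x)^{-4})$. By Sobolev embedding $\eta$, and
hence the coefficients, are uniformly H\"older continuous. Repeated Schauder
estimates then bound each $C^l$ norm of $\eta$ on $B_{1/4}$ by $O(r(x)^{-4})$.
Thus $\eta=O_\infty(r^{-4})$, which proves (i).

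(ii) The form $\gamma=\tilde\Omega^t-\Omega^t=\eta-F(\eta)$ is closed on the
end. Lift it to the complement of a ball in $\R^8$, where it is exact. By
cutting off a primitive we get a smooth closed form on $\R^8$ agreeing with
it near infinity, which we also call $\gamma$. Let $*_0$ be the Euclidean
Hodge star and $\gamma_+=\frac12(1+*_0)\gamma$. Since $*\eta=-\eta$, near
infinity we have
\[
\gamma_+=\tfrac12(*_0-*)\eta-\tfrac12(1+*_0)F(\eta).
\]
Here $*_0-*=O_\infty(r^{-8})$, while $\eta$ lies in $L^2$ and is
$O_\infty(r^{-4})$. So $\gamma_+$ is integrable and $O_\infty(r^{-8})$.

Now work with the Euclidean metric. By Lemma \ref{newton} there is a 4-form
$u=O_\infty(r^{-6})$ with $\Delta u=\gamma_+$. From $\d\gamma=0$ we get
$\d^*\gamma=2\d^*\gamma_+$, and so $\Delta\gamma=2\d\d^*\gamma_+$. Thus
$\gamma-2\d\d^*u$ is harmonic and tends to zero at infinity, and therefore
vanishes. Hence $\gamma=O_\infty(r^{-8})$, proving (ii).

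(iii) Suppose the conclusion fails for a sequence $t\to0$. By Theorem
\ref{bryant} the universal cover of $(M,\tilde g^t)$ has a nonzero parallel
$p$-form, and we may suppose $p\in\{1,2\}$ is independent of $t$. The region
$r\le R$ of $W_j$ lifts to the universal cover, so it carries a nonzero
$\tilde g^t$-parallel $p$-form. Normalize these forms to have length 1 at a
fixed $x\in W_j$, and pass to a subsequence along which their values at $x$
converge. Parallel transport for $\tilde g^t$ around any given loop in $W_j$
converges to that for the metric of $W_j$. So the limit is fixed by the
holonomy group of $W_j$, a contradiction.
\end{proof}

\section{A family of ALE Calabi--Yau orbifolds}\label{s4}

\subsection{The groups $G_k$}\label{s41}

Let $k\ge1$ be odd, and put $m=(k+1)(k^2+1)$ and $\zeta=e^{2\pi i/m}$. Note
that $k^4\equiv1\bmod m$. Define maps of $\C^4$ by
\begin{align*}
\alpha_k:(z_1,\dots,z_4)&\mapsto
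(\zeta z_1,\zeta^{k^2}z_2,\zeta^kz_3,\zeta^{k^3}z_4),\\
\beta:(z_1,\dots,z_4)&\mapsto(\bar z_2,-\bar z_1,\bar z_4,-\bar z_3).
\end{align*}
Then $\alpha_k\in\SU(4)$, while $\beta^*\omega_0=-\omega_0$ and
$\beta^*\theta_0=\bar\theta_0$. Also $\beta^2=-1=\alpha_k^{m/2}$ and
$\beta\alpha_k\beta^{-1}=\alpha_k^{-k^2}$. So $G_k=\an{\alpha_k,\beta}$ is a
subgroup of $\Spin(7)$ of order $2m$.

This group acts freely on $\R^8\setminus\{0\}$. For $\an{\alpha_k}$ does, as
$k$ is prime to $m$. And $(\alpha_k^u\beta)^2=\alpha_k^{u(1-k^2)+m/2}$ is
never 1, as the exponent is an odd multiple of $k+1$ and $m$ is an even one.

\subsection{Triangulating the junior simplex}\label{s42}

For the rest of \S\ref{s4} let $k\ge3$. We use the language of toric geometry
\cite{CLS}. Let $N$ be the lattice of $y\in\Z^4$ with $\sum y_i$ divisible by
$k-1$. Let $P_i$ be $k-1$ times the $i$th basis vector, and put
\begin{align*}
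E_1&=(-1,0,0,k),&E_2&=(k,-1,0,0),\\
E_3&=(0,k,-1,0),&E_4&=(0,0,k,-1).
\end{align*}
The $E_i$ span a sublattice of $N$ of index $(k^4-1)/(k-1)=m$, and
\[
mP_4=E_4+kE_3+k^2E_2+k^3E_1,
\]
with cyclic permutations. So the cone on the $E_i$ defines the toric variety
$\C^4/\an{\alpha_k}$, with $z_1,z_2,z_3,z_4$ corresponding to
$E_4,E_2,E_3,E_1$. In the hyperplane $\sum y_i=k-1$ we have three nested
lattice tetrahedra
\[
\Sigma_0=[P_1,P_2,P_3,P_4]\subset\Sigma_1=[E_2,P_2,E_4,P_4]\subset
\Sigma=[E_1,E_2,E_3,E_4].
\]
Each is preserved by the involution $S(y)=(y_3,y_4,y_1,y_2)$.

The $\C^4/\an{\alpha_k}$ belong to the `geometric progression' series of Dais,
Henk and Ziegler \cite{DHZ}, who showed that they have projective crepant
resolutions. We take from them the idea of working outwards from the dilated
standard simplex $\Sigma_0$, but we need a different kind of triangulation.

Let $h$ be a rational-valued {\it height function} on a finite set of lattice
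points. The sets $\{h=\ell\}$, for affine functions $\ell\le h$, span the cells
of a subdivision of its convex hull. Such subdivisions are called
{\it regular}. We use two standard facts \cite[\S2.3, \S4.3]{DRS}.
\begin{itemize}
\item[(R1)] For small $\epsilon>0$, the subdivision defined by
$h+\epsilon h'$ is obtained by subdividing each cell of $h$ using $h'$.
\item[(R2)] A regular triangulation of a polytope extends to a regular
triangulation on joining a point $v$ outside it to all boundary simplices
visible from $v$. This is called {\it placing} $v$.
\end{itemize}
We normalize volumes so that unimodular tetrahedra have volume 1.

\begin{dfn}
A $\Z_4$-{\it tetrahedron} is a lattice tetrahedron of volume 4 whose barycentre
is a lattice point. A lattice triangulation is {\it good} if it is regular and
$S$-invariant, one of its tetrahedra is a $\Z_4$-tetrahedron, and the rest are
unimodular.
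\end{dfn}

The cone on a $\Z_4$-tetrahedron defines the singularity $\C^4/\an{\alpha_1}$.
The barycentre divides it into four unimodular tetrahedra, so its faces are
unimodular triangles.

\begin{lem}\label{tri5}
If $k\ge5$ then $\Sigma_0$ has a good triangulation.
\end{lem}

\begin{proof}
Consider the heights $h_1(y)=|y|^2$ on the lattice points of $\Sigma_0$. For
$q\in\Z^4$ the function $\sum(y_i-q_i)(y_i-q_i-1)$ is nonnegative on $\Z^4$,
and vanishes just at the vertices of $q+[0,1]^4$. So the cells of $h_1$ are the
slices of unit cubes. These are unimodular tetrahedra, and octahedra of
volume~4.

Let $n=(k-1)/2$ and $O=(1,n-1,1,n-1)$. This is an interior lattice point of
$\Sigma_0$ fixed by $S$. Writing $x=y-O$, take coordinates
\[
(a,b,c)=(x_1+x_2,\;x_1+x_4,\;x_1+x_3).
\]
The lattice becomes the set of $(a,b,c)\in\Z^3$ with $a+b+c$ even, and
$S(a,b,c)=(-a,-b,c)$. The three diagonals of each octahedron are parallel to
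the three coordinate axes.

Now delete $O$ from the domain of $h_1$. The twelve lattice points nearest to
$O$ are the permutations of $(\pm1,\pm1,0)$, and they span a new cell, a
cuboctahedron $Q$. It consists of the eight tetrahedra at $O$ and half of each
of the six octahedra at $O$, so it has volume 20. The other halves become six
square pyramids, and the remaining cells are unchanged.

Define $h_2$ to be 1 at $(\pm1,\pm1,0)$, to be 3 at $(\pm1,0,1)$ and
$(0,\pm1,-1)$, and to be 0 at all other points. In $Q$ it has the cell
\[
T=[(0,1,1),(0,-1,1),(1,0,-1),(-1,0,-1)],
\]
which is a $\Z_4$-tetrahedron with barycentre $O$. The affine functions
$2a+c-1$ and $3a+2c-2$ give two more cells. They are pyramids of volume 2 on the
parallelogram with vertices $(0,\pm1,1),(1,\pm1,0)$, with apexes $(1,0,-1)$ and
$(1,0,1)$ respectively. The symmetry $(a,b,c)\mapsto(b,-a,-c)$ of $(Q,h_2)$
yields eight such pyramids in all. As $4+8\cdot2=20$, there are no other cells
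in $Q$.

Using (R1), refine the subdivision of $h_1$ first by $h_2$, and then by a generic
$S$-invariant height function $h_3$. The result is regular and $S$-invariant,
and contains $T$. Each other cell has its vertices among those of one of the
unimodular tetrahedra, octahedra or pyramids above. In these polytopes any four
noncoplanar vertices span a unimodular tetrahedron, and any five vertices
include a parallelogram. So it is enough to show that $h_3$ is not affine on any
of these parallelograms.

If the diagonals are $\{p,p'\}$ and $\{q,q'\}$, then
$h(p)+h(p')=h(q)+h(q')$ holds for all $S$-invariant $h$ only if $S$ exchanges
the two diagonals. This does not happen for the squares in the octahedra, as $S$
preserves the direction of each axis. Nor does it happen for the four
parallelograms inside $Q$, as $S$ does not fix their centres
$(\pm\frac12,0,\frac12)$ and $(0,\pm\frac12,-\frac12)$.
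\end{proof}

\begin{lem}\label{tri3}
If $k=3$ then $\Sigma_1$ has a good triangulation.
\end{lem}

\begin{proof}
Put $A_j=(3-j,j-1,0,0)$ for $0\le j\le3$, $V=(0,1,1,0)$ and $U=(0,1,0,1)$, and
denote images under $S$ by primes. Then $\Sigma_1=[A_0,A_3,A_0',A_3']$ has volume
18. Give $A_0,A_1,A_2,A_3,V,U$ the heights $0,2,6,14,0,6$, and extend these to
be $S$-invariant. The zero function defines the cell $[A_0,A_0',V,V']$, which has
volume 4 and barycentre $(1,0,1,0)$. Here are seven more cells, each with the
coefficients of the linear form $\ell(y)$ defining it:
\[
\begin{array}{ll@{\qquad}ll}
{[A_0,A_1,V,A_0']}&(1,3,-3,-9)&{[A_0,A_1,V,V']}&(1,3,-3,-1)\\
{[A_1,A_2,V,A_0']}&(1,5,-5,-15)&{[A_1,A_2,V,V']}&(1,5,-5,-1)\\
{[A_2,A_3,V,A_0']}&(-1,7,-7,-21)&{[A_2,A_3,V,U]}&(-1,7,-7,-1)\\
{[A_2,V,V',U]}&(0,6,-6,0).
\end{array}
\]
These are unimodular, as are their seven images under $S$. Since $4+14=18$,
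we have found all the cells.
\end{proof}

\begin{prop}\label{tri}
For each odd $k\ge3$ the simplex $\Sigma$ has a good triangulation. Its lattice
points are the $E_i$ and the lattice points of\/ $\Sigma_0$.
\end{prop}

\begin{proof}
If $k\ge5$, start from Lemma \ref{tri5} and place $E_2,E_4,E_1,E_3$ in turn. If
$k=3$, start from Lemma \ref{tri3} and place $E_1,E_3$. At each stage the
polytope is a tetrahedron, and the visible facets are defined by the following
linear forms.
\[
\begin{array}{lcl}
\text{polytope}&\text{new point}&\text{visible facets}\\\hline
\Sigma_0&E_2&y_2\\
{[E_2,P_2,P_3,P_4]}&E_4&y_4\\
\Sigma_1&E_1&y_1,\quad y_1+ky_2\\
{[E_1,E_2,P_2,E_4]}&E_3&y_3,\quad y_3+ky_4,\quad y_3+ky_4+k^2y_1
\end{array}
\]
Each form is integral and equals $-1$ at the new point. As the boundary triangles
are unimodular, so are all the new tetrahedra.

The first two steps join $E_2$ and $E_4$ to the facets $y_2=0$ and $y_4=0$ of
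$\Sigma_0$ respectively, and $[E_2,E_4]$ to the edge $[P_1,P_3]$. The last two join
$E_1$ to two facets of $\Sigma_1$, join $E_3$ to their images under $S$, and join
$[E_1,E_3]$ to the path $E_2P_4P_2E_4$. So the result is $S$-invariant, and it is
regular by (R2).

Adding the barycentre of the $\Z_4$-tetrahedron gives a unimodular triangulation.
Every lattice point of $\Sigma$ is a vertex of this, and its vertices other than
the $E_i$ lie in $\Sigma_0$.
\end{proof}

\subsection{The orbifolds $Y_k$}

Let $Y_k\to\C^4/\an{\alpha_k}$ be the toric morphism defined by a good
triangulation of $\Sigma$. It is crepant, it is projective as the triangulation
is regular, and it is an isomorphism away from $0$. The orbifold $Y_k$ has one
singular point $p$, modelled on $\C^4/\an{\alpha_1}$.

\begin{prop}\label{Yk}
The map $\beta$ lifts to an antiholomorphic involution $\sigma$ of\/ $Y_k$ whose
only fixed point is $p$, and $Y_k\setminus\{p\}$ is simply-connected. There is a
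$\sigma$-invariant K\"ahler metric on $Y_k$, with K\"ahler form
$\omega=\omega_0+O_\infty(r^{-8})$, for which the pull-back $\theta$ of
$\theta_0$ is parallel.
\end{prop}

\begin{proof}
On $\C^4/\an{\alpha_k}$ the involution $\beta$ is the composition of complex
conjugation, the toric automorphism $S$, and an element of the torus. Each of
these lifts to $Y_k$, and the lift $\sigma$ must fix $p$. Near a nonsingular fixed
point, the fixed set of $\sigma$ would be a totally real 4-manifold. This cannot
lie in the exceptional divisor, so $\sigma$ would have fixed points in
$(\C^4\setminus\{0\})/\an{\alpha_k}$. But it has none, as $G_k$ acts freely.

Any unimodular tetrahedron gives a Zariski open subset $\C^4$ of the complex
manifold $Y_k\setminus\{p\}$, which is therefore simply-connected.

As $Y_k$ is quasiprojective it has an orbifold K\"ahler form $\omega_1$. (Restrict
a Fubini--Study form, and add a small multiple of $\ddb$ of a cut-off of $|z|^2$ in
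the orbifold chart at $p$.) Away from the exceptional set $\omega_1=\ddb v$ for
some real $v$, since $H^2(\C^4\setminus\{0\},\R)$ and
$H^1(\C^4\setminus\{0\},{\mathcal O})$ vanish. Let $f$ be a smooth convex function
on $[0,\infty)$, constant near 0, with $f(x)=x$ for $x\ge1$. With $\lambda$ as in
\S\ref{s3} and $c$ large,
\[
\omega_2=\omega_1-\ddb\bigl(\lambda(r)v\bigr)+c\,\ddb f(r^2)
\]
is a K\"ahler form equal to $2c\,\omega_0$ for $r\ge2$. So
$\omega_3=(\omega_2-\sigma^*\omega_2)/4c$ is a K\"ahler form equal to $\omega_0$
for $r\ge2$, with $\sigma^*\omega_3=-\omega_3$.

By crepancy $\theta$ is nowhere zero. Theorem \ref{calabi} gives a unique
$u=O_\infty(r^{-5})$ such that $\omega=\omega_3+\ddb u$ is positive and
$\omega^4=\frac32\theta\w\bar\theta$. By uniqueness $u$ is $\sigma$-invariant. The
holomorphic form $\theta$ has constant length, so it is parallel.

On the end the equation gives $\Delta u=O_\infty(r^{-14})$ for the Euclidean
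Laplacian. Lift $\lambda(r)u$ to $\R^8$. It decays, so it is the Newtonian potential
of its Laplacian. Hence $u=O_\infty(r^{-6})$ by Lemma \ref{newton}, and
$\omega-\omega_0=O_\infty(r^{-8})$.
\end{proof}

\section{Proof of the construction}\label{s5}

\subsection{A class of $\Spin(7)$-orbifolds}

\begin{cond}\label{cond}
Let $(Y,J,g)$ be a K\"ahler 4-orbifold of bounded geometry with
$\Hol(g)\subseteq\SU(4)$. Suppose its singular set consists of points
$p_1,\dots,p_s$ with $s\ge1$, where $p_j$ is modelled on $\C^4/\an{\alpha_{k_j}}$
for some odd $k_j\ge1$. Let $\sigma$ be an antiholomorphic isometric involution of
$Y$ with fixed set $\{p_1,\dots,p_s\}$. If every $k_j$ is 1, suppose also that
$Y\setminus\{p_1,\dots,p_s\}$ is simply-connected.
\end{cond}

By \cite[Prop.~5.2]{Joy2}, the hypotheses of Joyce's theorem imply this condition,
with $Y$ compact and every $k_j=1$.

Assume Condition \ref{cond}. Let $\omega$ be the K\"ahler form, and $\theta$ a
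parallel $(4,0)$-form with $\omega^4=\frac32\theta\w\bar\theta$. We choose its
phase so that $\sigma^*\theta=\bar\theta$. Then
$\frac12\omega\w\omega+\mathop{\rm Re}\theta$ descends to $Z=Y/\an\sigma$, making it
a $\Spin(7)$-orbifold of bounded geometry.

\begin{prop}\label{normal}
We can identify $T_{p_j}Y$ with $\C^4/\an{\alpha_{k_j}}$ so that
$\omega,\theta,\d\sigma$ become $\omega_0,\theta_0,\beta$. Thus $Z$ is modelled at
$p_j$ on $(\R^8/G_{k_j},\Omega_0)$.
\end{prop}

\begin{proof}
Write $k=k_j$ and $\alpha=\alpha_k$. The case $k=1$ is \cite[Prop.~5.3]{Joy2}, so
let $k\ge3$. Choose a unitary basis of eigenvectors in which $\alpha$ is as in
\S\ref{s41} and $\theta=\theta_0$. Lift $\d\sigma$ to an antiunitary map $\gamma$ of
$\C^4$. It normalizes $\an\alpha$, and $\gamma^2=\alpha^l$ for some $l$. No such lift
has square 1, since it would fix a real 4-plane.

The weights $1,k,k^2,k^3$ are distinct modulo $m$, so $\gamma$ permutes the
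coordinate axes. If it takes the axis of weight 1 to that of weight $k^e$, then
$\gamma^{-1}\alpha\gamma=\alpha^{-k^e}$, and $\gamma$ multiplies the weight of every
axis by $k^e$. As $\gamma^2$ is diagonal, $e$ is 0 or 2. But $e=0$ gives
$\gamma^2=1$. Hence
\[
\gamma(z)=(a_1\bar z_2,a_2\bar z_1,a_3\bar z_4,a_4\bar z_3),\qquad|a_i|=1.
\]

The first two diagonal entries of $\gamma^2$ are mutually inverse. So
$\zeta^{l(1+k^2)}=1$, and $k+1$ divides $l$. Replacing $\gamma$ by $\alpha^u\gamma$
adds $u(1-k^2)$ to $l$. Now $\gcd(k^2-1,m)=2(k+1)$, and $m/2$ is an odd multiple of
$k+1$. So we can arrange that $l$ is 0 or $m/2$, and the former is excluded. Thus
$\gamma^2=-1$, giving $a_2=-a_1$ and $a_4=-a_3$.

From $\gamma^*\theta_0=\bar\theta_0$ we get $a_1a_3=\pm1$. Taking $u=(k^2+1)/2$
preserves $\gamma^2$ and changes this sign, so we may suppose $a_1a_3=1$. Conjugation
by $\diag(\bar a_1,1,\bar a_3,1)\in\SU(4)$ then fixes $\alpha$ and takes $\gamma$
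to~$\beta$.
\end{proof}

\subsection{The case when every $k_j$ is 1}

We recall two ALE $\Spin(7)$-manifolds $X_1,X_2$ asymptotic to $\R^8/G_1$, from
\cite[\S4.1, \S4.2]{Joy2}. The first is the quotient by $\beta$ of the blow-up of
$\C^4/\an{\alpha_1}$, with Calabi's metric of holonomy $\SU(4)$. There is another
$\SU(4)$-structure on $\R^8$ inducing $\Omega_0$, for which $\alpha_1$ and $\beta$
exchange r\^oles, and the same construction then gives $X_2$.

Thus $X_2$ is diffeomorphic to $X_1$, and the inclusion of its end induces an
isomorphism $G_1/\an\beta\cong\pi_1(X_2)$. The double cover of $X_2$ has holonomy
$\SU(4)$, and the covering involution reverses its K\"ahler form. So $X_2$ has no
nonzero parallel 1-forms or 2-forms. We define $X^1=X_2$.

\begin{prop}\label{one}
Suppose Condition \ref{cond} holds with every $k_j=1$, and let $M$ be made by gluing
$X^1$ into $Z$ at each $p_j$. Then $M$ is simply-connected, and the metrics of
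Theorem \ref{glue} have holonomy $\Spin(7)$.
\end{prop}

\begin{proof}
The fundamental group of $Z\setminus\{p_1,\dots,p_s\}$ is $\Z_2$, generated by the
loop near $p_1$ corresponding to $\beta$. The map $G_1\to\pi_1(X^1)$ is onto and
kills $\beta$. So $\pi_1(M)$ is trivial by van Kampen's theorem, as in
\cite[Prop.~5.9]{Joy2}. Now apply Theorem \ref{glue}(iii).
\end{proof}

\subsection{ALE manifolds with holonomy $\Spin(7)$}

\begin{thm}\label{ale}
For each odd $k\ge3$ there is a simply-connected ALE $\Spin(7)$-manifold $X^k$
asymptotic to $\R^8/G_k$, with holonomy equal to $\Spin(7)$. Its nonzero Betti
numbers are
\[
b^0=1,\qquad b^2=b^6=\tfrac1{12}(k^2-1)(k+3),\qquad b^4=\tfrac13k(k^2+2).
\]
\end{thm}

\begin{proof}
By Proposition \ref{Yk}, the pair $(Y_k,\sigma)$ satisfies Condition \ref{cond} with
$s=1$ and $k_1=1$, and $Z_k=Y_k/\an\sigma$ is an ALE $\Spin(7)$-orbifold asymptotic
to $\R^8/G_k$. Let $X^k$ be the result of gluing $X^1$ into $Z_k$. It is
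simply-connected with holonomy $\Spin(7)$ by Proposition \ref{one}, and ALE by
Theorem \ref{glue}(ii).

Let $\tilde Y_k$ be the blow-up of $Y_k$ at $p$. It is a crepant resolution of
$\C^4/\an{\alpha_k}$ on which $\sigma$ acts freely, and $\tilde Y_k/\an\sigma$ is the
result of gluing $X_1$ into $Z_k$. Now $X_1$ and $X_2$ are diffeomorphic, and are
attached along the rational homology sphere $S^7/G_1$. So by the Mayer--Vietoris
sequence, $X^k$ and $\tilde Y_k/\an\sigma$ have the same Betti numbers.

By the McKay correspondence for abelian groups \cite[\S5]{BaDa}, $\tilde Y_k$ has no
odd real cohomology, and has Euler characteristic $m$. A basis of
$H^2(\tilde Y_k,\R)$ is given by the exceptional divisors $D_v$. By Proposition
\ref{tri} these correspond to the $\binom{k+2}3$ lattice points $v$ of $\Sigma_0$, of
which $(k+1)/2$ are fixed by $S$. As $\sigma$ is antiholomorphic,
$\sigma^*[D_v]=-[D_{Sv}]$. Hence
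\[
b^2(X^k)=\frac12\left(\binom{k+2}3-\frac{k+1}2\right)=\frac{(k^2-1)(k+3)}{12}.
\]
Poincar\'e duality gives $b^6=b^2$, since $S^7/G_k$ is a rational homology sphere.
Finally $1+2b^2+b^4=m/2$, which determines $b^4$.
\end{proof}

\subsection{The general case}

We now have an ALE manifold $X^k$ for every odd $k$, and can prove our main result.

\begin{thm}\label{main}
Suppose Condition \ref{cond} holds. Let $M$ be the $8$-manifold made by gluing
$X^{k_j}$ into $Z=Y/\an\sigma$ at each $p_j$, using Proposition \ref{normal}. Then
$M$ has complete torsion-free $\Spin(7)$-structures with holonomy equal to
$\Spin(7)$. Moreover,
\begin{itemize}
\item[\rm(i)] if\/ $Y$ is compact then so is $M$;
\item[\rm(ii)] if $Z$ is asymptotically conical with rate $\nu$ then so is $M$, with
the same cone and rate $\max(\nu,-4)$;
\item[\rm(iii)] if $Z$ is ALE then so is $M$; and
\item[\rm(iv)] if\/ $Y\setminus\{p_1,\dots,p_s\}$ is simply-connected then so is $M$.
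\end{itemize}
\end{thm}

\begin{proof}
Apply Theorem \ref{glue} with $W_j=X^{k_j}$. This gives the torsion-free structures
and parts (i)--(iii). If every $k_j$ is 1 then the holonomy is $\Spin(7)$ by
Proposition \ref{one}. Otherwise some $W_j$ is simply-connected with holonomy
$\Spin(7)$ by Theorem \ref{ale}, and Theorem \ref{glue}(iii) applies. Part (iv)
follows as in Proposition \ref{one}, since for every $k$ the map
$G_k\to\pi_1(X^k)$ is onto and kills~$\beta$.
\end{proof}

\section{A compact example}\label{s6}

Lemma \ref{tri5} can also be used to create a point of type $\frac14(1,1,1,1)$ in a
compact orbifold which has none. Let $V$ be the Fermat sextic
$z_1^6+\cdots+z_6^6=0$ in $\CP^5$. Let $\Gamma\cong\Z_6^4$ be the group of diagonal
matrices of determinant 1 whose entries are sixth roots of unity, modulo scalars.
The map
\[
\sigma:[z_1,\dots,z_6]\mapsto[\bar z_3,\bar z_4,\bar z_1,\bar z_2,\bar z_6,-\bar z_5]
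\]
induces an antiholomorphic involution of $V/\Gamma$. The $\Gamma$-invariant function
$u=(z_1z_2z_5)^3/(z_3z_4z_6)^3$ satisfies $u\circ\sigma=-1/\bar u$. So $\sigma$ has no
fixed points where all the $z_i$ are nonzero.

Now $\CP^5/\Gamma$ is toric. Its fan consists of the cones over the faces of the
lattice simplex $\{y\in\R^6:y_i\ge0,\ \sum y_i=6\}$, with origin $(1,\dots,1)$, and
$\sigma$ acts on it by the permutation $S=(13)(24)(56)$. The hypersurface $V/\Gamma$
misses the torus fixed points, meets the other orbits transversely in irreducible
subvarieties, and meets each 1-dimensional orbit in a single point.

The face $y_5=y_6=0$ is the simplex $\Sigma_0$ for $k=7$. Subdivide the whole boundary
as in Lemma \ref{tri5}, omitting the point $O=(1,2,1,2,0,0)$ and using $h_1=|y|^2$,
then $h_2$ extended by zero, and then a generic $S$-invariant $h_3$. If $S$ preserves
a parallelogram in a 3-face then it preserves that face, and acts on it by a double
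transposition. So the proof of the lemma applies to every 3-face. Each is
triangulated, and all the tetrahedra are unimodular except $T$.

Let $Y$ be the inverse image of $V/\Gamma$ in the resulting toric variety. It is a
projective orbifold with trivial canonical bundle and one singular point $p$, modelled
on $\C^4/\an{\alpha_1}$. As in Proposition \ref{Yk}, $\sigma$ lifts to $Y$ and fixes
only $p$.

The group $\Gamma$ acts freely on the complement in $V$ of the surfaces $z_i=z_j=0$.
This complement is simply-connected, so $\pi_1(Y\setminus\{p\})$ is a quotient of
$\Gamma$. But $\Gamma$ is generated by the stabilizers of general points of those
surfaces. Over such a point $Y$ is modelled on $\C^2$ times the minimal resolution of
$\C^2/\Z_6$, which is simply-connected. Hence $\pi_1(Y\setminus\{p\})$ is trivial. The
orbifold Calabi conjecture gives a $\sigma$-invariant Ricci-flat K\"ahler metric, as
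in \cite[Prop.~5.2]{Joy2}. So Condition \ref{cond} holds, and we obtain a manifold $M$.

\begin{thm}
This compact, simply-connected $8$-manifold $M$ has metrics with holonomy $\Spin(7)$,
and Betti numbers $b^2=208$, $b^3=0$ and $b^4=887$.
\end{thm}

\begin{proof}
By Theorem \ref{main} it remains to find the Betti numbers. As in Theorem \ref{ale},
they are those of $\tilde Y/\an\sigma$, where $\tilde Y$ is the blow-up of $Y$ at $p$.
Now $\tilde Y$ is a smooth mirror of the sextic, so
$h^{p,q}(\tilde Y)=h^{4-p,q}(V)$ by \cite{BaBo}. This gives $b^2(\tilde Y)=426$,
$b^3(\tilde Y)=0$ and $\chi(\tilde Y)=2610$.

There is one irreducible divisor $D_v$ in $\tilde Y$ for each of the $462-31=431$
lattice points $v$ with at least two zero coordinates. A relation between them comes
from a rational function on $V$ with no zeros or poles where $z_1\cdots z_6\ne0$, and
such a function is a monomial. So the relations form a 5-dimensional space, and the
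$[D_v]$ span $H^2(\tilde Y,\R)$.

Again $\sigma^*[D_v]=-[D_{Sv}]$. Nine of the $v$ are fixed by $S$, and the
$(-1)$-eigenspace of $S$ on the relations has dimension 3. So
$b^2(M)=\frac12(431-9)-3=208$. Then $\chi(M)=1305$ and $b^3(M)=0$ give $b^4(M)=887$.
\end{proof}

\section{Conclusions}\label{s7}

Table \ref{tab} lists the first few of the ALE manifolds with holonomy $\Spin(7)$ from
Theorem \ref{ale}. No two of the $X^k$ are homotopy equivalent.

\begin{table}[htb]
\centering
\caption{The ALE manifolds $X^k$}\label{tab}
\medskip
\begin{tabular}{ccccc}
\hline
$k$&3&5&7&9\\
$|G_k|$&80&312&800&1640\\
$(b^2,b^4)$&(4,\,11)&(16,\,45)&(40,\,119)&(80,\,249)\\
\hline
\end{tabular}
\end{table}

By Theorem \ref{glue}, any $\Spin(7)$-orbifold of bounded geometry whose singularities
are all of the form $\R^8/G_k$ can be resolved, whether or not it comes from a
Calabi--Yau orbifold. The resolution has holonomy $\Spin(7)$ as soon as some $k>1$.

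We do not know a {\it compact} orbifold with such a singular point for $k>1$. The
example of \S\ref{s6} has $k=1$, so Joyce's theorem applies to it once $Y$ has been
found. We also do not know whether 80 is the least order of the group at infinity of
an ALE manifold with holonomy $\Spin(7)$, or whether every such manifold comes from a
Calabi--Yau orbifold as ours do.

\end{document}
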